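\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\co}{\mathbb{C}}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\ima}{{\rm Im}\,}
\newcommand{\rea}{{\rm Re}\,}
\newcommand{\fw}{\mathcal{F}_W^p}
\newcommand{\fa}{\mathcal{F}_\alpha^p}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cf}{\mathfrak{C}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\db}{\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\sloppy
\title[Classification of nearly invariant subspaces]
{Classification of nearly invariant subspaces \\ of Fock-type spaces of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
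We determine all nearly invariant subspaces without common zeros of the Fock-type spaces $\fa$, for every order $\alpha>0$ and every $p\in[1,\infty)$. The infinite-dimensional ones correspond bijectively to explicit finite collections of sectors and real polynomials. Each of them is generated by one function, which answers a question of Aleman, Baranov, Belov and Hedenmalm. The proof rests on a structure theorem for all mildly regular weights, with no assumption of symmetry or subharmonicity: up to finite dimension, nearly invariant subspaces correspond to global solutions of the obstacle problem, or equivalently to entire solutions of a Gauss curvature equation. For a weight of order $\rho$ the latter depend on at most $2\rho+1$ real parameters. This replaces de Branges' Ordering Theorem in spaces of large growth.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nearly invariant subspaces}
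Let $\mathcal H$ be a Banach space of entire functions in which point evaluations are bounded and zeros can be divided out. A closed subspace $\MM\subset\mathcal H$ is {\it nearly invariant} if $f(z)/z\in\MM$ for every $f\in\MM$ with $f(0)=0$. In this paper the term always includes the requirement that $\MM$ has {\it no common zeros}. Then $f(z)/(z-\lambda)\in\MM$ whenever $f\in \MM$ and $f(\lambda)=0$ (see \cite[Section 1.1]{abbh}).

In the Hardy space the analogous subspaces were described by Hitt and Sarason \cite{hitt,sar}. For entire functions the central result is the Ordering Theorem of de Branges \cite{br}, which underlies the description of nearly invariant subspaces of de Branges spaces \cite{mal}; see \cite{abb} for Cauchy--de Branges spaces. By duality, nearly invariant subspaces govern the invariant subspaces of Volterra and differentiation operators \cite{ab}. For integration on convex domains this leads to spaces of Fock type \cite{av}.

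The finite-dimensional case is elementary. If $\dim\MM=n+1$, then some nonzero $f\in\MM$ vanishes to order $n$ at the origin. Hence $\MM=z^{-n}f\,\pp_n=e^Q\pp_n$, where $Q$ is entire and $\pp_n$ denotes the polynomials of degree at most $n$. Our subject is the infinite-dimensional case.

\subsection{Weighted Fock-type spaces}
Let $1\le p<\infty$ and let $W=e^{-p\phi}$ be a positive continuous function on $\co$. The space $\fw$ consists of the entire functions with
$$
\|f\|^p=\int_\co |f|^pW\,dm_2<\infty ,
$$
where $m_2$ is area measure. For $\phi(z)=|z|^\alpha$ we denote it by $\fa$; a dilation reduces $\phi=c|z|^\alpha$ to this case.

Put $\jp z=2+|z|$ and $\ell(z)=\log\jp z$. A continuous real function $\psi$ will be called {\it regular} if, for some $N$,
\begin{equation}\label{reg}
|\psi(\zeta)-\psi(z)|\le N\ell(z)\qquad\text{whenever } |\zeta-z|\le \jp z^{-N}.
\end{equation}
The weight $W$ is regular if $\phi$ is. This is condition (6.1) of \cite{abbh}. It holds, for instance, when $\nabla\phi$ grows at most polynomially, and it implies that $\phi$ grows at most polynomially.

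The study of nearly invariant subspaces of $\fw$ was begun by Aleman, Baranov, Belov and Hedenmalm \cite{abbh}. They showed that in spaces of zero exponential type these subspaces are ordered by inclusion, so that for $\alpha<1$ the only proper ones in $\fa$ are the $\pp_n$. For $\alpha\ge1$ they showed that the ordering fails, and constructed proper infinite-dimensional examples. They also asked whether every nearly invariant subspace of $\fa$ has the form
$$
\MM_G=\overline{\rm Span}\,\Big\{\frac{G(z)}{z-\lambda}:\ G(\lambda)=0\Big\},\qquad G\in\fa .
$$

\subsection{Main results}
We consider three questions.
\medskip

a) What are the nearly invariant subspaces of $\fa$?
\smallskip

b) What describes them for a general weight?
\smallskip

c) What remains of the Ordering Theorem beyond zero exponential type?
\medskip

The answer to the first question is an explicit list. Let $\theta\in\rl/2\pi\mathbb Z$, let $m\le\alpha$ be a positive integer, and let $q$ be a real polynomial. We call $E=(\theta,m,q)$ an {\it end} if it is of one of the following types:
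\begin{itemize}
\item[(I)] $m=1$ and $q(t)=at$, where $a\in\rl$;
\item[(II)] $m\ge2$ and $q(t)=at^m-bt$, where $a\in\rl$, $b>0$;
\item[(III)] $m\ge2$, $q(0)=0$, and $q$ has degree $2m-1$ and positive leading coefficient.
\end{itemize}
For large $t$ with $0\le\arg t\le\pi$ put
\begin{equation}\label{end}
\eta=\frac{q'(t)}{mt^{m-1}},\qquad X=t^m+i\eta,\qquad
z_E(t)=e^{i\theta}X^{2/\alpha},\qquad V_E(t)=X^2+2\eta^2-4iq(t),
\end{equation}
where $\arg X=m\arg t+o(1)$. Thus $z_E$ maps the upper half-plane approximately onto $\{\theta<\arg z<\theta+2\pi m/\alpha\}$, which we call the {\it sector} of $E$. We say that $E'=(\theta',m',q')$ {\it follows} $E$ if $\theta'=\theta+2\pi m/\alpha$. An end with $m=\alpha$ follows itself.

A {\it configuration} is a set $\cf$ of ends, possibly empty, whose sectors are pairwise disjoint and which satisfies the following condition: if $E,E'\in\cf$, $E'$ follows $E$, and neither is of type III, then
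\begin{equation}\label{comp}
a'\ge(-1)^ma,\quad\text{with strict inequality unless both ends are of type I.}
\end{equation}
It is {\it degenerate} if $\alpha$ is an integer, $\cf$ consists of $\alpha$ ends of type I, and equality always holds in \eqref{comp}. Finally, let $\MM(\cf)$ be the set of all $f\in\fa$ such that, for every $E\in\cf$ and some $N$,
$$
f(z_E(t))\,e^{-V_E(t)}=O(|t|^N),\qquad t\to\infty,\quad \ima t\ge0 .
$$

\begin{theorem}\label{main1}
Let $\alpha>0$ and $1\le p<\infty$. The map $\cf\mapsto\MM(\cf)$ is a bijection from the set of nondegenerate configurations onto the set of infinite-dimensional nearly invariant subspaces of $\fa$. The inclusions between the subspaces $\MM(\cf)$ do not depend on $p$.
\end{theorem}

The empty configuration gives the whole space. For $1\le\alpha<2$ there is room for only one end, of type I. After a rotation the condition on $f$ reads
$$
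|f(z)e^{-z^\alpha}|\lesssim|z|^N\exp(4a\,\ima z^{\alpha/2}),\qquad \ima z^{\alpha/2}\ge a,\quad z\to\infty.
$$
So in this range every proper infinite-dimensional subspace is of the Phragm\'en--Lindel\"of kind found in \cite[Section 5]{abbh}. Ends of type III appear from $\alpha=2$ on, ends of type II only for $\alpha>2$, and a new multiplicity $m$ becomes available at each integer. Altogether the subspaces depend on $2\lfloor\alpha\rfloor$ real parameters.

The first consequence settles the problem posed in \cite{abbh}.

\begin{corollary}\label{cor1}
Every infinite-dimensional nearly invariant subspace of $\fa$ equals $\MM_G$ for some $G\in\fa$ with simple zeros. A subspace $e^Q\pp_n$ has this form if and only if $z^{n+1}e^Q\in\fa$. This fails, for example, for $\co\, e^{z^5}\subset\mathcal F^p_5$.
\end{corollary}

\begin{corollary}\label{cor2}
Let $G\in\fa$ have infinitely many zeros, all simple. The system $\{G(z)/(z-\lambda): G(\lambda)=0\}$ is incomplete in $\fa$ if and only if $G\in\MM(\cf)$ for some nonempty nondegenerate $\cf$. In particular, it is complete whenever the type of $G$ with respect to the order $\alpha$ is less than $1$.
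\end{corollary}

We pass to general weights. For a nearly invariant subspace $\MM$ put
$$
v_\MM(z)=\log\sup\{|f(z)|:\ f\in\MM,\ \|f\|\le1\}.
$$
This is a continuous subharmonic function. We write $u\preceq v$ if $u\le v+O(\ell)$ near infinity, and $u\approx v$ if $u\preceq v\preceq u$. The {\it mass} of a subharmonic function is the total mass of its Riesz measure. A {\it profile} is a global solution of the obstacle problem for $\phi$, that is, a subharmonic function $v\not\equiv-\infty$ on $\co$ such that
$$
v\le\phi\quad\text{in }\co,\qquad v\ \text{ is harmonic in }\{v<\phi\}.
$$

\begin{theorem}\label{main2}
Let $W$ be a regular weight and $1\le p<\infty$.
\begin{itemize}
\item[(i)] For every infinite-dimensional nearly invariant subspace $\MM\subset\fw$ there is a profile $v$ of infinite mass with $v_\MM\approx v$. Every profile of infinite mass arises in this way.
\item[(ii)] For two such subspaces, $v_{\MM_1}\preceq v_{\MM_2}$ if and only if $\MM_1\cap\MM_2$ has finite codimension in $\MM_1$. If $v_{\MM_1}\approx v_{\MM_2}$, then one of the subspaces contains the other.
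\end{itemize}
\end{theorem}

Our last theorem answers question c). Its smoothness assumption is no restriction, since a bounded change of $\phi$ does not change the space.

\begin{theorem}\label{main3}
Let $W$ be a smooth regular weight, and let $\mathcal U$ be the set of all solutions of the Gauss curvature equation
\begin{equation}\label{gauss}
\Delta u=We^{pu}\qquad\text{in }\co,
\end{equation}
with the topology of locally uniform convergence.
\begin{itemize}
\item[(i)] Theorem \ref{main2}\,{\rm(i)} remains true with elements of $\mathcal U$ in place of profiles.
\item[(ii)] If $\phi(z)\le o(|z|^{n+1})$ for an integer $n\ge0$, then $u\mapsto(u(0),\partial u(0),\dots,\partial^nu(0))$ is a homeomorphism of $\mathcal U$ onto a closed subset of $\rl\times\co^n$.
\end{itemize}
\end{theorem}

Thus, up to finite dimension, the nearly invariant subspaces depend on at most $2n+1$ real parameters. The one-parameter case $n=0$ is that of the Ordering Theorem. By Theorem \ref{main1}, the spaces $\fa$ with $n\le\alpha<n+1$ already have families with $2n$ parameters.

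Several of our tools come from earlier work. The use of Cauchy transforms of annihilating functionals follows \cite{br,abb,abbh}. The envelope in Section \ref{gen} is a variant of the envelopes with prescribed singularities of Ross and Witt Nystr\"om \cite{rw}, and we compare it with $v_\MM$ by the method of Demailly \cite{dem}. Kraus \cite{kr} and Ivrii \cite{iv} related the Gauss curvature equation to zero sets and invariant subspaces of a weighted Bergman space in the disc.

For $\phi=|z|^2$ the profiles are known from Sakai's classification of null quadrature domains \cite{sak}; see \cite{efw} for higher dimensions and \cite{gm} for simply connected quadrature domains with power weights. For other $\alpha$ the problem has a conical singularity at infinity, and we solve it in Section \ref{obst}. There we use Weiss's monotonicity formula \cite{we} and a weak form of the Schottky double construction (cf. \cite{gu}) which requires no regularity of the free boundary. The finite-dimensional ambiguity left by Theorem \ref{main2} is removed for $\fa$ in Section \ref{clas}. For general weights we leave it open.
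\medskip

\noindent{\bf Problem.} {\it For which regular weights does $v_{\MM_1}\approx v_{\MM_2}$ imply $\MM_1=\MM_2$ for all infinite-dimensional nearly invariant subspaces?}
\medskip

We write $A\lesssim B$ if $A\le CB$ with a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The constants $C$ and $K$ may change from line to line. The disc with center $z$ and radius $r$ is $D(z,r)$.


\section{Preliminaries on Cauchy transforms and subharmonic functions}

In this section and the next, $W$ is regular. If $\psi$ is regular and $1\le r<\infty$, the mean value inequality on the disc in \eqref{reg} gives, for entire $f$,
\begin{equation}\label{point}
|f(z)|e^{-\psi(z)}\le\jp z^K\|fe^{-\psi}\|_{L^r(D(z,1))}.
\end{equation}
In particular, $v_\MM\le\phi+K\ell$.

\begin{lemma}\label{solid}
Let $\MM\subset\fw$ be nearly invariant.
\begin{itemize}
\item[(i)] The closure of $\mathcal D_\MM=\{f\in\MM: zf\in\MM\}$ has codimension at most one in $\MM$.
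\item[(ii)] There is $n_0$ such that $\MM$ contains every $f\in\fw$ with $\int|f|^2e^{-2v_\MM}\jp z^{2n_0}dm_2<\infty$. In particular, for large $n$ it contains every entire $f$ with $|f|\lesssim e^{v_\MM}\jp z^{-n}$.
\end{itemize}
\end{lemma}

\begin{proof}
A functional on $\fw$ has the form $\Psi(F)=\int Fge^{-\phi}dm_2$ with $g\in L^{p'}(\co)$, where $1<p'\le\infty$ is the conjugate exponent. Put
$$
\mathcal C^\Psi_F(z)=\int_\co\frac{F(\zeta)g(\zeta)e^{-\phi(\zeta)}}{z-\zeta}\,dm_2(\zeta),\qquad
\gamma(z)=\|g\|_{p'}+\int_{D(z,1)}\frac{|g(\zeta)|}{|z-\zeta|}\,dm_2(\zeta).
$$
By Young's inequality the $L^2$ norms of $\gamma$ over unit discs are bounded, so $\gamma\jp z^{-2}\in L^2(\co)$. By \eqref{point},
\begin{equation}\label{cb}
|\mathcal C^\Psi_F(z)|\lesssim\jp z^K\gamma(z)\|F\|.
\end{equation}
Also,
\begin{equation}\label{ca}
R^{-2}\int_{R<|z|<2R}|z\mathcal C_F^\Psi(z)-\Psi(F)|\,dm_2(z)\to0,\qquad R\to\infty,
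\end{equation}
because $R^{-2}\int_{R<|z|<2R}|\zeta||z-\zeta|^{-1}dm_2(z)$ is bounded and tends to $0$ for each $\zeta$.

Suppose that $\Psi$ annihilates $\mathcal D_\MM$ and $\gamma(z)<\infty$. If $F\in\MM$ and $F(z)=0$, then $F(\zeta)/(z-\zeta)$ belongs to $\mathcal D_\MM$, so $\mathcal C^\Psi_F(z)=0$. Hence there is a number $u(z)$ such that
\begin{equation}\label{cu}
\mathcal C^\Psi_F(z)=u(z)F(z),\qquad F\in\MM .
\end{equation}

(i) If the codimension exceeds one, there are $F_1,F_2\in\MM$ and functionals $\Psi_1,\Psi_2$ annihilating $\mathcal D_\MM$ with $\Psi_i(F_j)=\delta_{ij}$. The matrix $(z\mathcal C^{\Psi_i}_{F_j}(z))$ is singular a.e. by \eqref{cu}. By \eqref{ca} it is close to the identity on most of a large annulus, a contradiction.

(ii) Let $\Psi$ annihilate $\MM$. Using \eqref{cu} with an $F$ which does not vanish near a given point, we see that $\db u=\pi ge^{-\phi}$ in the sense of distributions. By \eqref{cb} and \eqref{cu}, $|u|\lesssim e^{-v_\MM}\jp z^K\gamma$. So $fu\in L^1(\co)$ if $n_0=K+2$. Taking $\chi\in C_c^\infty(\co)$ equal to $1$ near $0$, we get
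$$
\pi\Psi(f)=-\lim_{R\to\infty}\int_\co fu\,\db[\chi(z/R)]\,dm_2=0 .
$$
Hence $f\in\MM$. The last assertion follows since $v_\MM\le\phi+K\ell$.
\end{proof}

By Jensen's formula, a function subharmonic near infinity has infinite mass there if and only if its mean over $|z|=r$, divided by $\log r$, tends to $+\infty$. This property is preserved by $\approx$. If $\dim\MM=\infty$, then $\MM$ contains nonzero functions vanishing to arbitrarily high order at $0$, so $v_\MM$ has infinite mass.

Suppose that $\psi$ is subharmonic in $\co$ and has mass at least $n$ in $D(0,R)$. Choose a measure $\sigma$ of mass $n$ on this disc, dominated by the Riesz measure, and put $\psi^{[n]}=\psi-\int\log|z-\zeta|\,d\sigma(\zeta)$. This defines a subharmonic function, continuous if $\psi$ is, and
\begin{equation}\label{borrow}
\psi-n\log|z|-n\le\psi^{[n]}\le\psi-n\log|z|+n,\qquad |z|\ge2R .
\end{equation}

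We need the following case of the Ohsawa--Takegoshi theorem \cite{ot}.

\begin{theorem}\label{OT}
Let $\psi$ be subharmonic in $\co$, $\psi(\lambda)>-\infty$ and $\rho>0$. Then there is an entire function $f$ with $f(\lambda)=e^{\psi(\lambda)}$ and
$$
\int_\co|f|^2e^{-2\psi}\big(1+|z-\lambda|/\rho\big)^{-4}dm_2\le C\rho^2 ,
$$
where $C$ is an absolute constant.
\end{theorem}

\begin{lemma}\label{peak}
Let $\psi$ be subharmonic of infinite mass, let $\chi$ be regular, and let $n>0$. There is $C$ such that for every subharmonic $s$ with $\psi\le s\le\chi$ and every $\lambda$ with $|\lambda|\ge C$, some entire function $f$ satisfies
$$
|f(\lambda)|\ge e^{s(\lambda)}\jp\lambda^{-C},\qquad |f|\le e^{\chi}\jp z^{-n},\qquad
\int_{|z|>C}|f|^2e^{-2s}\jp z^{2n}dm_2<\infty .
$$
\end{lemma}

\begin{proof}
We may assume that $s(\lambda)>-\infty$. All constants below are independent of $s$ and $\lambda$. Let $\nu=n+K+2$, where $K$ is the constant in \eqref{point} for $\chi$ and $r=2$. The mean of $s$ over $|z|=R$ is at least that of $\psi$, and its mean over $|z|=1$ is at most that of $\chi$. By Jensen's formula, $s$ has mass at least $\nu$ in a fixed disc $D(0,R)$. By \eqref{borrow} and the maximum principle, $s^{[\nu]}\le\chi-\nu\ell+C$ in $\co$.

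Since $1+|z-\lambda|\le\jp z\jp\lambda$, Theorem \ref{OT} gives $f$ with
$$
f(\lambda)=\jp\lambda^{-2}e^{s^{[\nu]}(\lambda)},\qquad \int_\co|f|^2e^{-2s^{[\nu]}}\jp z^{-4}dm_2\lesssim1 .
$$
Then $|f|\lesssim e^\chi\jp z^{-n}$ by \eqref{point}. In view of \eqref{borrow}, a fixed multiple of $f$ has the required properties.
\end{proof}

\begin{lemma}\label{prof}
Let $v$ be a profile.
\begin{itemize}
\item[(i)] The function $v$ is regular.
\item[(ii)] If $s$ is subharmonic, $s\le\phi+K\ell$ in $\co$ with $K\ge0$, and $s-v$ is bounded above, then $s\le v+K'\ell$, where $K'$ depends only on $K$, $\phi$ and $v$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The Riesz measure of $v$ is supported by the closed set $\Lambda=\{v=\phi\}$, and $v|_\Lambda$ is continuous. So $v$ is continuous by the continuity principle \cite[Section 3.1]{ran}.

Let $D=D(z,\jp z^{-N})$ and $\omega=N\ell(z)$, with $N$ as in \eqref{reg} for $\phi$. Since $v\le\phi$ and the circular means of $v$ are at least $v(0)$, we have $\int_D|v|\,dm_2\le\jp z^C$. If the concentric disc $\frac12D$ misses $\Lambda$, then $v$ is harmonic there, and hence $|\nabla v|\le\jp z^{C}$ in $\frac14D$.

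Suppose that $\frac12D$ meets $\Lambda$. The function $y=\phi(z)+\omega-v$ is nonnegative and superharmonic in $D$, harmonic in $D\setminus\Lambda$, and at most $2\omega$ on $D\cap\Lambda$. Let $h$ be the Poisson integral of $y|_{\partial D}$. The maximum principle gives $0\le h\le y\le h+2\omega$. As $h\le 2\omega$ at some point of $\frac12D$, Harnack's inequality yields $0\le y\le20\omega$ in $\frac12D$. In both cases \eqref{reg} holds for $v$ with a larger $N$.

(ii) The function $s-v-(K+1)\log|z|$ is subharmonic in $\{|z|>1\}\setminus\Lambda$ and tends to $-\infty$ at infinity. On the unit circle and on $\Lambda\cap\{|z|\ge1\}$ it is bounded above independently of $s$. It remains to apply the maximum principle.
\end{proof}


\section{Proof of Theorem \ref{main2}}\label{gen}

For $G\in\fw$ with $G(0)=1$, the operator $T_Gf=(f-f(0)G)/z$ is bounded on $\fw$. A closed subspace $\MM\ni G$ without common zeros is nearly invariant if and only if it is $T_G$-invariant, and then $T_G\MM=\mathcal D_\MM$. By induction on the degree, for every polynomial $P$,
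\begin{equation}\label{TG}
(P(T_G)f)(z)=P(1/z)f(z)+O(\|f\|\,|G(z)|),\qquad |z|>1 .
\end{equation}

\medskip\noindent
{\bf Step 1:} {\it An envelope.}
Let $u$ be a continuous subharmonic function of infinite mass with $u\le\phi+K\ell$. Choose $C$ so that $\psi=u^{[K]}-C\le\min(u,\phi)$. Let $\mathcal S(u)$ be the family of all subharmonic $s$ with $\psi\le s\le\phi$ which coincide with $\psi$ outside some compact set. Let $\widehat u$ be the upper semicontinuous regularization of $\sup\mathcal S(u)$. Then $\widehat u$ is subharmonic, $\widehat u\le\phi$ and $u\preceq\widehat u$.

Each point where $\widehat u<\phi$ lies in a disc $D$ with $\sup_{\overline D}\widehat u<\inf_{\overline D}\phi$. The family $\mathcal S(u)$ is closed under taking maxima and under Poisson modification in $D$. By Perron's theorem, $\widehat u$ is harmonic in $D$. Thus $\widehat u$ is a profile of infinite mass.

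\medskip\noindent
{\bf Step 2:} {\it From a subspace to a profile.}
Let $u=v_\MM$ and $s\in\mathcal S(u)$. Apply Lemma \ref{peak} with $\chi=\phi$ and $n=\max(n_0,3)$. The resulting function satisfies $\|f\|\lesssim1$. Since $s\le v_\MM$ near infinity, Lemma \ref{solid} shows that $f\in\MM$. Therefore $s(\lambda)\le v_\MM(\lambda)+C\ell(\lambda)$ for $|\lambda|\ge C$, with $C$ independent of $s$. Hence $\widehat u\approx v_\MM$.

\medskip\noindent
{\bf Step 3:} {\it From a profile to a subspace.}
Let $v$ be a profile of infinite mass. Let $\mathcal E\subset\fw$ be the space of entire functions with $|f|\lesssim e^v\jp z^{-3}$, and let $\MM$ be its closure. By Lemma \ref{prof}\,(i), we may apply Lemma \ref{peak} with $\psi=s=\chi=v$ and any $n$. This shows that $\dim\mathcal E=\infty$ and $v\preceq v_\MM$.

Zeros can be divided out in $\mathcal E$, so $\mathcal E$ has no common zeros. For $G\in\mathcal E$ with $G(0)=1$, the operator $T_G$ preserves $\mathcal E$ and hence $\MM$. Thus $\MM$ is nearly invariant. Lemma \ref{prof}\,(ii), applied to $\log|f|$ with $f\in\mathcal E$ and $\|f\|=1$, gives $v_\MM\preceq v$. This proves (i).

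\medskip\noindent
{\bf Step 4:} {\it Comparison of two subspaces.}
Put $\MM_0=\MM_1\cap\MM_2$, and suppose that $v_{\MM_1}\preceq v_{\MM_2}$. Fix a large $n$. Dividing out a zero of order at least $n$ at the origin, we find $G\in\MM_1$ with $G(0)=1$ and $|G|\lesssim e^{v_{\MM_1}}\jp z^{-n}$. By \eqref{TG} and Lemma \ref{solid}\,(ii), $T_G^n\MM_1\subset\MM_0$. By Lemma \ref{solid}\,(i), the adjoint of $T_G|_{\MM_1}$ has kernel of dimension at most one, so its $n$th power has kernel of dimension at most $n$. Hence $\dim\MM_1/\MM_0\le n$.

Conversely, let $\dim\MM_1/\MM_0<\infty$. Then $\MM_0$ is nonzero and zeros can be divided out in it, so it is nearly invariant. Take $G\in\MM_0$ with $G(0)=1$, and let $P$ be the characteristic polynomial of $T_G$ on $\MM_1/\MM_0$. Then $P(T_G)$ maps $\MM_1$ boundedly into $\MM_0$, and \eqref{TG} gives $v_{\MM_1}\preceq v_{\MM_0}\le v_{\MM_2}$.

Finally, let $v_{\MM_1}\approx v_{\MM_2}$. Then $\MM_0$ has finite codimension in $\MM=\MM_1+\MM_2$, so $\MM$ is closed. Choose $G\in\MM_0$ with $G(0)=1$ and $|G|\lesssim e^{v_{\MM_0}}\jp z^{-n}$. Then $\MM$ is $T_G$-invariant, hence nearly invariant, and $T_G^n\MM\subset\MM_0$ as above. The operator induced by $T_G$ on $\MM/\MM_0$ is nilpotent, and its range has codimension at most one by Lemma \ref{solid}\,(i). So it has at most one Jordan block, and its invariant subspaces $\MM_1/\MM_0$ and $\MM_2/\MM_0$ are comparable. \qed


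\section{Ends and configurations}\label{ends}

In Sections \ref{ends}--\ref{clas} we take $\phi=|z|^\alpha$. We shall use the formulas \eqref{end} for more general triples $E=(\theta,m,q)$, in which $q=\sum_{j<2m}a_jt^j$ is a real Laurent series convergent near infinity, with $a_0=0$. Its polynomial part is denoted by $q^+$.

Put $\xi=t^m$, so that $\eta=dq/d\xi$ and $X=\xi+i\eta$. We regard $\xi$ and $X$ as points of the Riemann surface of the logarithm. Since $X^{1/m}=t+O(1)$, the map $t\mapsto X$ is conformal near infinity. Note that $\phi(z_E)=|X|^2$. A direct computation gives
\begin{gather}
dV_E=2(\xi-i\eta)\,dX,\label{dV}\\
w_E:=|X|^2-\rea V_E=2(\ima\xi)^2+2(\ima\eta)^2+4\,\ima\xi\,\rea\eta-4\,\ima q .\label{wE}
\end{gather}
For real $t$ we have $\xi-i\eta=\overline X$, and $w_E$ vanishes together with its gradient. The three types of ends come from the following lemma.

\begin{lemma}\label{pos}
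If $w_E\ge0$ for all large $t$ in the upper half-plane, then either $q^+=at^m$ or $q^+$ is of type {\rm II} or {\rm III}. Conversely, if $E$ is an end, then $w_E\ge0$ for all such $t$.
\end{lemma}

\begin{proof}
By \eqref{wE}, $w_E(t)$ does not depend on $a_m$, so let $a_m=0$. If now $q^+=0$, both assertions are clear. Otherwise $m\ge2$, and $j=\deg q^+$ satisfies $0<j<2m$, $j\ne m$. Write $t=re^{i\beta}$ and note that $|\eta|^2=O(r^{2j-2m})=o(r^j)$. On the rays $\beta=\pi l/m$, $1\le l\le m-1$,
$$
w_E=-4a_jr^j\sin(\pi jl/m)+o(r^j).
$$
So $w_E\ge0$ implies $a_j\sin(\pi jl/m)\le0$ for these $l$, with strict inequality for $l=1$. But
$$
\sum_{l=1}^{m-1}\sin(\pi jl/m)\sin(\pi l/m)=0,\qquad 1<j<2m-1 .
$$
Hence either $j=1$ and $a_j<0$, or $j=2m-1$ and $a_j>0$.

Conversely, let $E$ be of type II or III. In small fixed angles around the above rays, $-\ima q\gtrsim r^j$, and so $w_E\ge-2|\eta|^2-4\,\ima q>0$. In the rest of the half-plane, $(\ima\xi)^2\gtrsim r^{2m}\sin^2\beta$. The contribution of the monomial $t^k$ to $\ima\xi\,\rea\eta-\ima q$ is
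$$
r^k\Big(\frac km\sin m\beta\,\cos(k-m)\beta-\sin k\beta\Big)=O(r^k\sin^2\beta),
$$
because the bracket vanishes to second order at $0$ and $\pi$. Since $k<2m$, we get $w_E\ge0$.
\end{proof}

Let $\Omega_E$ be the image under $z_E$ of the set $\{\ima t>0,\ |t|>R\}$, with $R$ large. Near a ray $\arg z=\theta_0$ we use the coordinates $x+iy=(e^{-i\theta_0}z)^{\alpha/2}$. Near the initial and the terminal ray of its sector, $\Omega_E$ is given for large $x$ by
$$
y>\gamma_E^-(x):=\eta(x^{1/m})\qquad\text{and}\qquad y<\gamma_E^+(x):=(-1)^m\eta(-x^{1/m}),
$$
respectively. Consider a family of triples with disjoint sectors. Near infinity, the maps $z_E$ are injective and have disjoint images if and only if
\begin{equation}\label{gap}
\gamma_E^+(x)\le\gamma_{E'}^-(x)\quad\text{for large $x$, whenever $E'$ follows $E$.}
\end{equation}
For type III we have $\gamma_E^-\to+\infty$ and $\gamma_E^+\to-\infty$. For types I and II (with $b=0$ for type I),
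$$
\gamma_E^-=a-\frac bm\,x^{1/m-1},\qquad \gamma_E^+=(-1)^ma+\frac bm\,x^{1/m-1}.
$$
Thus, for ends, \eqref{gap} is equivalent to \eqref{comp}.

Given a configuration $\cf$, define near infinity
$$
v_\cf=\rea V_E\circ z_E^{-1}\quad\text{in }\Omega_E,\ E\in\cf,\qquad v_\cf=\phi\quad\text{elsewhere}.
$$
By Lemma \ref{pos}, $v_\cf\le\phi$. The function $v_\cf$ is locally $C^{1,1}$, and $|\nabla v_\cf|\lesssim|z|^{\alpha-1}$ by \eqref{dV}. Its Laplacian vanishes in the domains $\Omega_E$ and equals $\Delta\phi$ a.e. outside them, so it is subharmonic. By \eqref{point},
\begin{equation}\label{MC}
\MM(\cf)=\{f\in\fa:\ \log|f|\preceq v_\cf\}.
\end{equation}

If $\cf$ is degenerate, then $v_\cf$ is harmonic near infinity. If it is not, then either the sectors leave a free angle, or some difference $\gamma_{E'}^--\gamma_E^+$ in \eqref{gap} has a positive, possibly infinite, limit. In both cases $v_\cf=\phi$ on a half-strip
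\begin{equation}\label{strip}
\Sigma=\{e^{i\theta_0}(x+iy)^{2/\alpha}:\ x>x_0,\ y_1<y<y_2\}.
\end{equation}
Since $\Delta\phi\,dm_2=4\,dx\,dy$, the function $v_\cf$ then has infinite mass.

Next we record how $V_E$, as a function of $X$, depends on $q$. Let $q_0,q_1$ be convergent Puiseux series in $\xi$ at infinity which are $o(|\xi|^2)$, and let $q_s=(1-s)q_0+sq_1$. For large $X$ in a fixed sector, the equation $X=\xi+i\,dq_s/d\xi$ has a unique solution $\xi_s=X(1+o(1))$. The corresponding value of $V$ is
$$
V_s(X)=X^2-2(X-\xi_s)^2-4iq_s(\xi_s).
$$
The right-hand side is stationary with respect to $\xi_s$. Therefore
\begin{equation}\label{var}
\partial_sV_s(X)=-4i\,(q_1-q_0)(\xi_s),\qquad 0\le s\le1.
\end{equation}

\begin{lemma}\label{inj}
If $v_\cf\approx v_{\cf'}$, then $\cf=\cf'$.
\end{lemma}

\begin{proof}
The limit of $r^{-\alpha}v_\cf(re^{i\vartheta})$ equals $\cos\alpha(\vartheta-\theta)$ in the sector of an end $(\theta,m,q)\in\cf$, and equals $1$ elsewhere. The set where it is less than $1$ is a union of angles of opening $2\pi/\alpha$, and these angles are the same for $\cf$ and $\cf'$.

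Fix one of them. Let it be the angle number $l$, $0\le l<m$, in the sector of $E\in\cf$, and the angle number $l'$ in the sector of $E'\in\cf'$. Multiplying $X,\xi,\eta$ by $e^{-i\pi l}$ changes neither $V_E$ nor the relation $X=\xi+i\,dq/d\xi$. After doing this for both ends, $X$ is the same function of $z$ for $E$ and $E'$, with $0<\arg X<\pi$, and the polynomials become
$$
q_0(\xi)=q(e^{i\pi l/m}\xi^{1/m}),\qquad q_1(\xi)=q'(e^{i\pi l'/m'}\xi^{1/m'}).
$$
(Here $q'$ is the polynomial of $E'$.) If $q_0\ne q_1$, then \eqref{var} gives $V_1-V_0=cX^\kappa(1+o(1))$ with $c\ne0$ and $\kappa>0$. This contradicts $v_\cf\approx v_{\cf'}$. So $q_0=q_1$.

The function $q_0$ is linear exactly when $E$ is of type I, and then $m=1$, $l=0$. Otherwise its highest nonlinear term is $a_je^{i\pi lj/m}\xi^{j/m}$, where either $j=1$, $a_j<0$, or $j=2m-1$, $a_j>0$. The exponent determines $m$ and the type, and then the argument of the coefficient determines $l$. This determines $\theta$ and $q$, so $E=E'$.
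\end{proof}


\section{The obstacle problem for $|z|^\alpha$}\label{obst}

\begin{theorem}\label{free}
Let $v$ be a profile of infinite mass for $\phi=|z|^\alpha$. Then $v=v_\cf+O(1)$ near infinity for some nondegenerate configuration $\cf$.
\end{theorem}

\begin{proof}
Put $w=\phi-v$, $\Omega=\{w>0\}$ and $\Lambda=\{w=0\}$. The set $\Lambda$ is unbounded, since the mass is infinite. The function $w$ is continuous, nonnegative and subharmonic in $\Omega$, hence subharmonic in $\co$. Thus $0\le\Delta w\le\Delta\phi$. It follows that $w\in W^{2,r}_{\rm loc}(\co\setminus\{0\})$ for all $r<\infty$, and that $\nabla w=0$ on $\Lambda\setminus\{0\}$. The mean of $w$ over $|z|=R$ is at most $R^\alpha-v(0)$, so $w\lesssim\jp z^\alpha$.

The proof is a study of the function
$$
\Phi(z)=\frac2\alpha\,z\,\partial v(z).
$$
Away from the origin it is continuous, holomorphic in $\Omega$, and equal to $|z|^\alpha$ on $\Lambda$.

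\medskip\noindent
{\bf Step 1:} {\it $|\Phi(z)|=(1+o(1))|z|^\alpha$, and the winding number $k$ of $\Phi$ on large circles satisfies $0\le k\le\alpha$.}

Write $v(e^{s+i\vartheta})=e^{\alpha s}h(s,\vartheta)$, so that $h\le1$ and
\begin{equation}\label{Phi}
\Phi=|z|^\alpha\big(h+(h_s-ih_\vartheta)/\alpha\big).
\end{equation}
Interior estimates for the functions $R^{-\alpha}w(Rz)$ show that $h$ and $\nabla h$ are bounded and uniformly continuous for $s\ge0$. We have $h_{ss}+2\alpha h_s+\alpha^2h+h_{\vartheta\vartheta}=0$ where $h<1$, and $h_s=0$ where $h=1$. Multiplying by $h_s$ and integrating in $\vartheta$, we obtain Weiss's identity
$$
J'(s)=-4\alpha\int_0^{2\pi}h_s^2\,d\vartheta,\qquad
J(s)=\int_0^{2\pi}(h_s^2+\alpha^2h^2-h_\vartheta^2)\,d\vartheta .
$$
As $J$ is bounded, it has a limit $J(\infty)$, and $h_s$ is square integrable over $s\ge0$. By uniform continuity, $h_s\to0$ uniformly as $s\to\infty$.

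Let $H$ be a limit point of $h(s,\cdot)$ in $C^1$ as $s\to\infty$. Then $H\le1$, and $H''+\alpha^2H=0$ where $H<1$. Since $H'=0$ where $H=1$, there are two possibilities:
\begin{itemize}
\item[(a)] $H=A\cos\alpha(\vartheta-\theta)$ on the whole circle, with $0\le A<1$;
\item[(b)] $\{H<1\}$ consists of $k\le\alpha$ arcs $(\theta_j,\theta_j+2\pi/\alpha)$, on which $H=\cos\alpha(\vartheta-\theta_j)$.
\end{itemize}
In both cases $J(\infty)=\alpha^2|\{H=1\}|$. In case (b) the function $H-iH'/\alpha$ is unimodular and has winding number $k$. By \eqref{Phi}, it suffices to exclude (a).

If (a) occurs, then $J(\infty)=0$, and so every limit point has the form $A\cos\alpha(\vartheta-\theta)$ with $0\le A\le1$. Since $\Lambda$ is unbounded, $A=1$ for some limit point; in particular, $\alpha$ is an integer. By \eqref{Phi},
$$
\Phi(z)=z^\alpha\big(c(|z|)+o(1)\big),\qquad c(r)=\frac1{2\pi i}\int_{|z|=r}\Phi(z)z^{-\alpha-1}dz .
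$$
Stokes' formula gives $c'(r)=\frac1{2\pi\alpha}\int_{|z|=r}z^{-\alpha}\Delta v\,|dz|$ for a.e. $r$. The measure $\Delta v\ge0$ is carried by $\Lambda$, where $c(|z|)z^\alpha=(1+o(1))|z|^\alpha$. Hence $\rea(\bar c\,c')\ge0$ for large $r$, and $|c(r)|$ has a limit. So all limit points have the same $A$, a contradiction.

\medskip\noindent
{\bf Step 2:} {\it The branches of $\Phi^{-1}$ have convergent expansions at infinity.}

From now on we work in a region $|z|\ge R_0$ in which $\Phi\ne0$. If $k<\alpha$, put $\kappa=\alpha-k$ and $B=z(\Phi/z^k)^{-1/\kappa}$; this is single-valued by Step 1. If $k=\alpha$, put $\kappa=1$ and $B=z^\alpha/\Phi$. In both cases $B$ is holomorphic in $\Omega$, and locally
\begin{equation}\label{B}
z^\alpha=\Phi B^\kappa
\end{equation}
up to a unimodular constant. Thus $|B|=1$ on $\Lambda$, and $|B|\to1$ at infinity.

Let $U=\{|\zeta|>R\}$, where $R>\max_{|z|=R_0}|\Phi|$, and let $U'=U\setminus\rl_+$. The map $\Phi$ is proper over $U$. It cannot equal a constant from $U$ on a component of $\Omega\cap\{|z|>R_0\}$: such a component would be bounded, with $w=0$ on its boundary, contrary to the maximum principle. For $\zeta\in U'$, all solutions of $\Phi(z)=\zeta$ lie in $\Omega$. By the argument principle there are exactly $k$ of them, $z_1(\zeta),\dots,z_k(\zeta)$, counted with multiplicity. For $n\ge1$ define the bounded function
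$$
S_n(\zeta)=\sum_{j=1}^kB(z_j(\zeta))^n+\sum_{j=1}^k\overline{B(z_j(\bar\zeta))}^{\,-n},\qquad \zeta\in U'.
$$

We claim that $S_n$ extends holomorphically to $U$. Let $\omega=\chi(\zeta)\,d\zeta$ with $\chi\in C_c^\infty(U)$. The Jacobian of $\Phi$ vanishes a.e. on $\Lambda$, because $\ima\Phi=0$ there. We change variables in $\Omega$, where $\Phi$ preserves orientation and $\overline\Phi$ reverses it, and then integrate by parts:
$$
\int_US_n\,d\omega=\int B^n\,\Phi^*d\omega-\int\overline B^{\,-n}\,\overline\Phi^{\,*}d\omega
=-\int d(B^n)\wedge\Phi^*\omega+\int d(\overline B^{\,-n})\wedge\overline\Phi^{\,*}\omega .
$$
This is legitimate since $B$ and $\Phi$ are continuous and belong to $W^{1,2}_{\rm loc}$, and the forms have compact support. In $\Omega$ the last two integrands vanish, being of types $(2,0)$ and $(0,2)$. On $\Lambda$ we have $\overline\Phi=\Phi$ and $\overline B^{\,-n}=B^n$, so the differentials of these functions, and with them the two integrands, agree a.e. on $\Lambda$. Hence $\int S_n\,d\omega=0$, and the claim follows from Weyl's lemma.

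Being bounded, $S_n$ is holomorphic at infinity as well. By Newton's identities, the numbers $B(z_j(\zeta))$ are roots of a monic polynomial of degree $2k$ whose coefficients are holomorphic in $U\cup\{\infty\}$. By Puiseux's theorem, after increasing $R$, its roots are given in $U'$ by convergent power series in $\zeta^{-1/d}$ for some $d$, any two of which are identical or nowhere equal.

Near any point of $\Phi^{-1}(U')$, therefore, $B$ is a holomorphic function of $\Phi$, and by \eqref{B} so is $z$. Thus $\Phi$ is an unramified covering over the simply connected domain $U'$. Its inverse branches have the form
\begin{equation}\label{puis}
z_j(\zeta)=e^{i\theta_j}\zeta^{1/\alpha}\Big(1+\sum_{n\ge1}c_{jn}\zeta^{-n/d}\Big),\qquad 0<\arg\zeta<2\pi ,
\end{equation}
with series convergent for $|\zeta|>R$, if $R$ is large.

\medskip\noindent
{\bf Step 3:} {\it The shape of $\Omega$ near infinity.}

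The $k$ {\it sheets} $z_j(U')$ are disjoint subsets of $\Omega$. Their union is dense in $\Omega$ near infinity, because $\Phi$ is an open map there. (So $\Omega$ is bounded if $k=0$.) Each sheet has two {\it edges} $z_j(x\pm i0)$, $x>R$. Along an edge,
$$
dw=d|z_j|^\alpha-\alpha\,\rea(x\,dz_j/z_j).
$$
By \eqref{puis}, $dw/dx$ is a convergent Puiseux series, so $w$ is eventually constant or strictly monotone. After increasing $R$, each edge lies either in $\Lambda$ or in $\Omega$.

If an edge lies in $\Omega$, the continuation of $z_j$ across the slit is again inverse to $\Phi$, and so it is one of the branches \eqref{puis}. In this way the sheets are joined into chains and cycles. A cycle of $m$ sheets would give a single-valued function of $\zeta^{1/m}$ with a pole at infinity and with values in $\Omega$. This is impossible, since $\Lambda$ is unbounded.

Consider a chain of $m$ sheets and put $\zeta=\tau^{2m}$. We obtain an injective holomorphic map
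$$
z=e^{i\theta}X^{2/\alpha},\qquad X=\tau^m g(\tau),\qquad g(\tau)\to1,
$$
from a neighborhood of infinity in the upper half-plane into $\Omega$. It extends continuously to both real half-axes and maps them into $\Lambda$. Different chains have disjoint images, and these images exhaust $\Omega$ near infinity.

For real $\tau$ we have $|X|^2=\Phi=\tau^{2m}$, that is, $|g|=1$. By reflection, $g$ is holomorphic at infinity. The function $Y=\Phi/X=\tau^m/g$ equals $\overline X$ on the real axis. Hence we can write
$$
\frac{X+Y}2=t^m,\qquad \frac{X-Y}{2i}=\eta(t),
$$
where $t=\tau+O(1)$ is a coordinate at infinity which is real on the real axis, and $\eta=O(t^{m-1})$ is a real Laurent series. The primitive $q=\int\eta\,d(t^m)$ is a real Laurent series of degree less than $2m$, with no constant term, plus a term $c\log t$ with $c$ real. By \eqref{dV},
$$
dv=\alpha\,\rea(\Phi\,dz/z)=2\,\rea(Y\,dX)=\rea dV_E,\qquad E=(\theta,m,q).
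$$
So $w$ differs from \eqref{wE} by a constant. Since $w=0$ on both half-axes, this constant and $c$ are zero.

We have shown that, near infinity, $\Omega$ is a disjoint union of domains $\Omega_E$, with injective maps $z_E$, and that $w=w_E$ in $\Omega_E$. In particular, the sectors are disjoint and \eqref{gap} holds.

\medskip\noindent
{\bf Step 4:} {\it End of the proof.}

Replace each $q$ by $q^+$. This changes $\gamma_E^\pm$ by $O(1/x)$, and the new functions $\gamma_E^\pm$ are finite combinations of powers of $x$ with exponents greater than $-1$. So \eqref{gap} persists. By Lemma \ref{pos}, each new triple is an end, unless $q^+=at^m$ with $m\ge2$. In that case we replace it by the $m$ ends $(\theta+2\pi l/\alpha,\,1,\,(-1)^lat)$, $0\le l<m$. These have the same outer boundary curves, satisfy \eqref{comp} among themselves, and together define the same function $w_E=2(\ima X-a)^2$. We obtain a configuration $\cf$.

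To compare $v$ with $v_\cf$, let $q_s=(1-s)q^++sq$, and fix a large $X$ with $-1<\arg X<m\pi+1$. Put $w_s=|X|^2-\rea V_s(X)$ if $0<\arg\xi_s<m\pi$, and $w_s=0$ otherwise. By \eqref{wE}, $w_s$ is continuous in $s$. Since $q-q^+$ is bounded, \eqref{var} gives $w_1-w_0=O(1)$. Summing over the chains, we get $v=v_\cf+O(1)$. Finally, $\cf$ is nondegenerate because $v$ has infinite mass.
\end{proof}


\section{Proof of Theorem \ref{main1} and its corollaries}\label{clas}

Fix a nondegenerate configuration $\cf$. We first extend $v_\cf$ to the plane. Take a large $R$ and $C>\max_{|z|=R}v_\cf$. Then take $A>0$ so large that $u=v_\cf+A\log(|z|/R)>C$ on $|z|=2R$. The function $\psi_0$ equal to $C$ for $|z|\le R$, to $\max(u,C)$ for $R\le|z|\le2R$, and to $u$ for $|z|\ge2R$, is subharmonic of infinite mass. Put $\psi=\psi_0^{[A]}$. Then $\psi$ is regular and subharmonic in $\co$, and near infinity
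$$
\psi=v_\cf+O(1),\qquad \Delta\psi=\Delta v_\cf .
$$
Let $\mathcal E_n$ be the space of entire functions with $|f|\lesssim e^{\psi}\jp z^{-n}$. Then $\mathcal E_n\subset\MM(\cf)$ for $n\ge3$.

\begin{proposition}\label{closed}
$\MM(\cf)$ is an infinite-dimensional nearly invariant subspace of $\fa$, and $v_{\MM(\cf)}\approx v_\cf$.
\end{proposition}

\begin{proof}
Closedness is proved as in \cite[Section 5.2]{abbh}. Let $f\in\MM(\cf)$, $\|f\|\le1$, and $E\in\cf$. Since $\rea V_E=\phi(z_E)$ for real $t$, \eqref{point} gives $|f(z_E(t))e^{-V_E(t)}|\le C|t|^K$ on the boundary of $\{\ima t>0,\ |t|>R\}$, with $C,K$ independent of $f$. By the Phragm\'en--Lindel\"of principle the same bound holds inside. Hence $\MM(\cf)$ is closed and $v_{\MM(\cf)}\preceq v_\cf$.

Lemma \ref{peak} with $s=\chi=\psi$ shows that $v_\cf\preceq v_{\MM(\cf)}$, and that $\mathcal E_n\ne\{0\}$ for all $n$. So the dimension is infinite. By \eqref{MC}, zeros can be divided out in $\MM(\cf)$; in particular, there are no common zeros.
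\end{proof}

The next proposition removes the finite-dimensional ambiguity in Theorem \ref{main2}. The idea is to multiply $f$ by a decaying factor which is holomorphic outside the half-strip \eqref{strip}, and to repair the product by solving a $\db$-equation with peak functions (cf. \cite{mmo}).

\begin{proposition}\label{dense}
For every $n\ge3$ the space $\mathcal E_n$ is dense in $\MM(\cf)$.
\end{proposition}

\begin{proof}
Put $\rho(z)=\jp z^{1-\alpha/2}$, $d(z,\lambda)=1+|z-\lambda|/\rho(\lambda)$ and $\delta=\min(1,\alpha/2)$. We shall use the dichotomy
\begin{equation}\label{dich}
\jp z\asymp\jp\lambda\quad\text{if }|z-\lambda|\le\jp\lambda/2,\qquad
d(z,\lambda)\gtrsim(\jp z+\jp\lambda)^\delta\quad\text{otherwise}.
\end{equation}
The map $z\mapsto x+iy$ in \eqref{strip} has derivative of modulus $\asymp1/\rho(z)$. We are free to increase $x_0$.

\medskip\noindent
{\bf Step 1:} {\it For every $N$ there are entire functions $P_\lambda$, $\lambda\in\Sigma$, such that}
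\begin{equation}\label{P}
P_\lambda(\lambda)=1,\qquad |P_\lambda(z)|\lesssim e^{\psi(z)-\phi(\lambda)}d(z,\lambda)^{-N}.
\end{equation}

Let $\nu$ be large. There is $L$ such that $\psi$ has mass at least $\nu$ in $\Sigma\cap D(\lambda,L\rho(\lambda))$ for all $\lambda\in\Sigma$. Let $\sigma$ be a part of this mass of size $\nu$. Its density is $O(\rho(\lambda)^{-2})$, and so, uniformly in $z$ and $\lambda$,
$$
\int\log\frac{|z-\zeta|}{\rho(\lambda)}\,d\sigma(\zeta)=\nu\log d(z,\lambda)+O(1).
$$
Subtracting this potential from $\psi$ leaves a subharmonic function, whose value at $\lambda$ is $\phi(\lambda)+O(1)$. Theorem \ref{OT} gives $P_\lambda$ with $P_\lambda(\lambda)=1$ and
$$
\int_\co|P_\lambda|^2e^{-2\psi}d(z,\lambda)^{2\nu-4}dm_2\lesssim\rho(\lambda)^2e^{-2\phi(\lambda)}.
$$
Let $r=\min(\rho(z),\rho(\lambda))$. Since $\psi$ is continuous and $0\le\Delta\psi\lesssim\rho^{-2}$ near infinity, $\psi$ differs in $D(z,r)$ from a harmonic function by $O(1)$. The mean value inequality in this disc gives
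$$
|P_\lambda(z)|\lesssim\frac{\rho(\lambda)}r\,e^{\psi(z)-\phi(\lambda)}d(z,\lambda)^{2-\nu}.
$$
By \eqref{dich}, $\rho(\lambda)/r\lesssim d(z,\lambda)^{C}$ with $C=C(\alpha)$, and \eqref{P} follows. The function $P_\lambda/P_\lambda(\lambda')$ serves for all $\lambda'$ close to $\lambda$, so we may assume that $P_\lambda$ depends measurably on $\lambda$.

\medskip\noindent
{\bf Step 2:} {\it The multipliers.}

Let $\Gamma\subset\Sigma$ be the curve $x\ge x_0+1$, $y=(y_1+y_2)/2$, and let $z_0$ be its endpoint. A suitable unimodular multiple $g_0$ of $(z-z_0)^{1/4}$ is holomorphic in $\co\setminus\Gamma$ and satisfies $\rea g_0\asymp|z|^{1/4}$ near infinity. Take a smooth function $0\le\kappa\le1$, supported in $\Sigma$ and equal to $1$ near $\Gamma$, with $|\nabla\kappa|\lesssim1/\rho$. For $0<\varepsilon<1$ put
$$
\chi_\varepsilon=\exp\big(-\varepsilon[(1-\kappa)g_0+\kappa|z|^{1/4}]\big).
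$$
Then $\chi_\varepsilon$ is smooth, $\chi_\varepsilon\to1$ pointwise as $\varepsilon\to0$, and $\db\chi_\varepsilon$ is supported in $\Sigma$. Moreover, for some $c>0$,
$$
|\chi_\varepsilon|\lesssim e^{-c\varepsilon|z|^{1/4}},\qquad
\rho\,|\db\chi_\varepsilon|\lesssim\varepsilon|z|^{1/4}e^{-c\varepsilon|z|^{1/4}}\lesssim1 .
$$

\medskip\noindent
{\bf Step 3:} {\it The approximation.}

Let $f\in\MM(\cf)$, so that $|f|\lesssim e^\psi\jp z^K$. By dominated convergence, $(f\chi_\varepsilon-f)e^{-\phi}$ and $F_\varepsilon=|f|e^{-\phi}\rho\,|\db\chi_\varepsilon|$ tend to $0$ in $L^p(\co)$. For fixed $\varepsilon$, both $F_\varepsilon$ and $f\chi_\varepsilon e^{-\psi}$ decay faster than any power. Put
$$
u_\varepsilon(z)=\frac1\pi\int_\Sigma\frac{P_\lambda(z)}{z-\lambda}\,f(\lambda)\,\db\chi_\varepsilon(\lambda)\,dm_2(\lambda).
$$
Then $\db u_\varepsilon=f\db\chi_\varepsilon$, so $f_\varepsilon=f\chi_\varepsilon-u_\varepsilon$ is entire. By \eqref{P},
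$$
|u_\varepsilon(z)|e^{-\psi(z)}\lesssim\int_\Sigma\frac{d(z,\lambda)^{-N}}{\rho(\lambda)|z-\lambda|}\,F_\varepsilon(\lambda)\,dm_2(\lambda).
$$
In the first region of \eqref{dich} we have $\rho(z)\asymp\rho(\lambda)$, and the integrals of the kernel in either variable are uniformly bounded. In the second region the kernel is $O((\jp z+\jp\lambda)^{\alpha-N\delta})$. For large $N$, Schur's test gives $\|u_\varepsilon e^{-\psi}\|_{L^p}\lesssim\|F_\varepsilon\|_{L^p}$. Since $\psi\le\phi+O(1)$, we conclude that $f_\varepsilon\to f$ in $\fa$. The same splitting shows that $|u_\varepsilon|e^{-\psi}=O(\jp z^{\alpha-N\delta})$ for fixed $\varepsilon$. Hence $f_\varepsilon\in\mathcal E_n$ if $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Proposition \ref{closed} and Lemma \ref{inj}, the map $\cf\mapsto\MM(\cf)$ is well defined and injective. Let $\MM$ be an infinite-dimensional nearly invariant subspace. By Theorems \ref{main2} and \ref{free}, $v_\MM\approx v_\cf$ for a nondegenerate $\cf$. Then $\MM\subset\MM(\cf)$ by \eqref{MC}, and $\MM\supset\mathcal E_n$ for large $n$ by Lemma \ref{solid}. Proposition \ref{dense} gives $\MM=\MM(\cf)$.

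Finally, by \eqref{MC} and Proposition \ref{closed}, $\MM(\cf)\subset\MM(\cf')$ if and only if $v_\cf\preceq v_{\cf'}$. This condition does not involve $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\MM=\MM(\cf)$. Choose points $z_j$ with $j\le\jp{z_j}^C$ so that every disc $D(z,\jp z^{-\alpha})$ contains one of them. Choose $f_j\in\MM$ with $\|f_j\|<1$ and $|f_j(z_j)|>\frac12e^{v_\MM(z_j)}$. By Baire's theorem we may assume that $f_2$ does not vanish at the zeros of $f_1$. Put
$$
G=\sum_{j\ge1}j^{-2}\omega_jf_j\in\MM,
$$
where the $\omega_j$ are independent and uniformly distributed in the unit disc.

Fix $i\in\{1,2\}$ and all $\omega_j$ with $j\ne i$. A meromorphic function has countably many critical values, so $G$ has a multiple zero in $\{f_i\ne0\}$ for only countably many values of $\omega_i$. Thus almost surely all zeros of $G$ are simple. The probability that $|G(z_j)|<j^{-3}e^{v_\MM(z_j)}$ is at most $4/j^2$. By the Borel--Cantelli lemma we can fix $G$ with simple zeros and with $\log|G(z_j)|\ge v_\cf(z_j)-C\ell(z_j)$ for large $j$. Since $|\nabla v_\cf|\lesssim|z|^{\alpha-1}$, this $G$ has the following property:
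$$
\log|G|\preceq u\ \text{ and }\ |\nabla u|\lesssim|z|^{\alpha-1}\text{ near infinity}\quad\Longrightarrow\quad v_\cf\preceq u .
$$

If $G$ had finitely many zeros, we could take $u=\rea Q$ with a polynomial $Q$ of degree at most $\alpha$, and $v_\cf$ would have finite mass. So $\MM_G\subset\MM$ is an infinite-dimensional nearly invariant subspace, say $\MM_G=\MM(\cf')$. Taking $u=v_{\cf'}$, we get $\MM\subset\MM_G$.

The equality $\MM_G=e^Q\pp_n$ means that $G=Pe^Q$ with $\deg P=n+1$, which gives the second assertion. Finally, $\int_0^{2\pi}e^{-pr^5(1-\cos5\vartheta)}d\vartheta\asymp r^{-5/2}$ for large $r$. Hence $e^{z^5}\in\mathcal F_5^p$ and $ze^{z^5}\notin\mathcal F_5^p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By \eqref{MC}, $G\in\MM(\cf)$ if and only if $\MM_G\subset\MM(\cf)$. So the first assertion follows from Theorem \ref{main1}. Suppose that $G\in\MM(\cf)$ has type less than $1$, and let $E\in\cf$. Then $G(z_E(t))e^{-V_E(t)}$ grows at most polynomially in the upper half-plane and is $O(e^{-c|t|^{2m}})$ on the real axis. Such a function vanishes identically, a contradiction.
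\end{proof}


\section{The Gauss curvature equation and proof of Theorem \ref{main3}}

By a subsolution of \eqref{gauss} we mean a continuous function $u$ with $\Delta u\ge We^{pu}$ in the sense of distributions. Every subsolution in $\co$ satisfies
\begin{equation}\label{ahl}
u\le\phi+K\ell
\end{equation}
with $K$ independent of $u$. This is Ahlfors' lemma. Indeed, let $\delta=\jp z^{-N}$ and $c=\inf_{D(z,\delta)}W$. In $D(z,\delta)$ the function $u$ is majorized by
$$
U(\zeta)=\frac1p\log\frac{8\delta^2}{pc\,(\delta^2-|\zeta-z|^2)^2},
$$
which solves $\Delta U=ce^{pU}$ and tends to $+\infty$ at the boundary. Now put $\zeta=z$ and use \eqref{reg}.

We also need the Denjoy--Carleman--Ahlfors theorem for subharmonic functions (see \cite{heins} or \cite[Chapter 8]{hay}): {\it if $s_1,\dots,s_k$, $k\ge2$, are nonnegative nonconstant subharmonic functions in $\co$ with $s_is_j=0$ for $i\ne j$, then $\max_js_j(z)$ is not $o(|z|^{k/2})$.}

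\begin{proof}[Proof of Theorem \ref{main3}]
(i) It suffices to show that profiles of infinite mass and solutions of infinite mass represent the same $\approx$-classes. Put $\beta=\log(1+|z|^2)$, so that $\Delta\beta=4(1+|z|^2)^{-2}$.

Let $u\in\mathcal U$ have infinite mass. By \eqref{ahl}, Step 1 of Section \ref{gen} produces a profile $\widehat u$ with $u\preceq\widehat u$. Let $s\in\mathcal S(u)$ and $A>2$. The function $y=s+\beta-u-A\log|z|$ tends to $-\infty$ at infinity, so it attains its maximum over $|z|\ge1$. At an interior maximum point $\Delta u\ge\Delta\beta$, since otherwise $y$ would be strictly subharmonic nearby. By \eqref{gauss}, at such a point $s-u\le\phi-u\le C\ell$. Hence, for a large fixed $A$, the maximum of $y$ is bounded independently of $s$. This gives $\widehat u\approx u$.

Conversely, let $v$ be a profile of infinite mass. For large $C$ the function $u_0=v^{[6]}+\beta-C$ satisfies $We^{pu_0}\le\Delta\beta\le\Delta u_0$. Let $u_R$ be the solution of $\Delta u=We^{pu}$ in $D(0,R)$ with boundary values $u_0$, extended by $u_0$ outside this disc. By the comparison principle, the functions $u_R\ge u_0$ are subsolutions in $\co$ and increase with $R$. By \eqref{ahl} and Lemma \ref{prof}\,(ii), $u_R\le v+K'\ell$ for all $R$. So $u=\lim u_R$ belongs to $\mathcal U$, and $u\approx v$.

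(ii) Suppose that $u_1\ne u_2$ have the same image. The difference $y=u_1-u_2$ satisfies $\Delta y=cy$ with a smooth function $c>0$. By the Hartman--Wintner theorem \cite{hw},
$$
y(z)=\rea(bz^k)+o(|z|^k),\qquad z\to0,
$$
for some finite $k$ and $b\ne0$. Our assumption means that $k\ge n+1$. Thus $y$ has alternating signs on $2k$ short segments issuing from the origin.

These segments lie in different components of $\{y\ne0\}$. Otherwise there would be a Jordan curve through $0$ on which, say, $y\ge0$, and which surrounds a point where $y<0$. This contradicts the maximum principle. Restrict $|y|$ to each of these $2k$ components and extend it by zero. The resulting functions are subharmonic, and the Denjoy--Carleman--Ahlfors theorem shows that $|y|$ is not $o(|z|^{n+1})$.

On the other hand, the circular means of $u_i$ are at least $u_i(0)$, so by \eqref{ahl} the means of $|u_i|$ over $|z|=r$ are $o(r^{n+1})$. Since $|y|$ is subharmonic, $|y|=o(|z|^{n+1})$. This contradiction proves injectivity.

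By \eqref{ahl}, the functions $u\in\mathcal U$ and their Laplacians are locally uniformly bounded above. Those with $u(0)\ge-C$ are therefore bounded in $L^1_{\rm loc}$, and by elliptic estimates they form a compact subset of $C^\infty(\co)$. So our map is continuous and proper, and hence it is a homeomorphism onto a closed set.
\end{proof}


\end{document}
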